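\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{stmaryrd}

\newtheorem{defn}{Definition}[section]
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Ct}{\CC\llbracket t\rrbracket}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fitt}{Fitt}

\title{Algebraization of Smoothings \\ via Poisson Brackets}
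\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study whether a projective variety with a formal smoothing has an algebraic one. For semi-log canonical Calabi--Yau varieties, we prove that it does, and that the smoothing can be chosen to carry any given polarization. Neither a log structure nor the vanishing of $H^2(\cO)$ is assumed; the proof reglues a given smoothing along Hamiltonian flows. In general, the answer is negative. We construct a projective normal crossing surface which has a semistable analytic smoothing, but no smoothing by algebraic spaces. It follows that algebraic smoothability is neither closed nor constructible in projective families.
\end{abstract}

\section{Introduction}

Given a singular projective variety $X$ over $\CC$, deformation theory constructs a smoothing one order at a time. Its output is a formal family over $\Ct$. Grothendieck's existence theorem turns this family into a projective one as soon as an ample line bundle $L$ extends to all orders, and the obstructions to extending $L$ lie in $H^2(X,\cO_X)$.

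Already for K3 surfaces, these obstructions need not vanish, so a given formal smoothing need not be algebraic. In most applications, however, any smoothing of $X$ will do. The relevant question is therefore whether the existence of a formal smoothing implies the existence of a possibly different algebraic one.

\subsubsection*{Our Setup: Three Notions of Smoothing}

A \emph{variety} is a connected reduced scheme of finite type over $\CC$ and of pure dimension $n$; it may be reducible. We write $A_N = \CC[t]/(t^{N+1})$, and $\Delta$ is a disk with coordinate $t$, which we shrink whenever necessary. Let $X$ be a projective variety.
\begin{itemize}
\item A \emph{formal smoothing} is a compatible system of flat deformations $X_N$ of $X$ over $A_N$ such that, for some $a$ independent of $N$, the Fitting ideal $\Fitt_n(\Omega^1_{X_N/A_N})$ contains $t^a$; cf.~\cite[Defn.~11.6]{Tziolas}.
\item An \emph{analytic smoothing} is a proper flat holomorphic map $\X \to \Delta$ with central fiber $X$ whose other fibers $\X_t$ are smooth.
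\item An \emph{algebraic smoothing} is a proper flat morphism from an algebraic space to a smooth pointed curve with central fiber $X$ whose other fibers are smooth. It is a \emph{projective smoothing of $(X,L)$} if $L$ extends to a relatively ample line bundle.
\end{itemize}
By Artin approximation, $X$ has a formal smoothing if and only if it has an analytic one, see Lemma~\ref{formal-analytic}. A \emph{Calabi--Yau variety} is, in this paper, a projective Gorenstein variety with semi-log canonical (slc) singularities and $\omega_X \cong \cO_X$. We impose no vanishing of cohomology, so degenerations of abelian and of hyperk\"ahler varieties are included.

\subsubsection*{The Main Result: Calabi--Yau Smoothings Can Be Polarized}

\begin{thm}\label{main}
Let $X$ be a Calabi--Yau variety which has a formal smoothing. Then $(X,L)$ has a projective smoothing for every ample line bundle $L$.
\end{thm}

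Theorem~\ref{main-precise} below is more precise. It starts from an analytic smoothing and gives a projective family over $\Ct$ with the same completed local rings. It also covers smoothings whose total space has torsion canonical class.

Formal smoothability is known to imply algebraic smoothability if $H^2(X,\cO_X) = 0$, or if $\omega_X$ or its dual is an ample line bundle; see Nobile \cite[Thm.~5.7]{Nobile}, and \cite{FFP,FMR} for applications and further criteria. In these cases, the given formal family is itself algebraizable. For log toroidal log Calabi--Yau spaces, Felten proves in \cite{FeltenBook} that deformations together with a line bundle are unobstructed. This gives projective versions of the logarithmic smoothing theorems of \cite{Friedman,KN,CLM,FFR}, and it is the earlier result closest to Theorem~\ref{main}. It depends on toric local models for the singularities. Theorem~\ref{main} allows arbitrary Gorenstein slc singularities, whose deformations may well be obstructed, and it does not matter how the formal smoothing was found. For instance, it removes the assumption $H^2(X,\cO_X) = 0$ under which the analytic smoothings of projective Calabi--Yau varieties in \cite{Tenie} are known to be projective, at the price of changing the smoothing.

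\subsubsection*{The Strategy of the Proof}

Let $\X \to \Delta$ be an analytic smoothing. We keep its local pieces and change their gluing. There are two steps.

\textbf{Regluing.} A relative Poisson structure $\pi$ on $\X$ turns the logarithms of the transition functions of $L$ into Hamiltonian vector fields. Regluing along their flows changes the obstruction to extending $L$ by the class
$$P_L(\pi) = \pi\big(c_1(L)^2\big) \in H^2(X,\cO_X).$$
When these classes span $H^2(X,\cO_X)$, we can cancel the obstruction in every order. To keep the new gluing maps a cocycle, we solve a Maurer--Cartan equation with a central curvature term, in which both the curvature and the bracket are among the unknowns.

\textbf{Bivectors.} On a Calabi--Yau family, bivectors correspond to forms of degree $n-2$. We take these forms from a semistable model of $\X$, where $P_L$ becomes the square of a Lefschetz operator. Although $L$ is no longer ample on this model, its logarithmic Chern class is proportional to that of an ample bundle. Thus, $P_L$ is surjective by the logarithmic hard Lefschetz theorem.

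Gluing prescribed local deformations by means of a curved Maurer--Cartan equation is the technique of \cite{CLM} and \cite{FeltenGerstenhaber}; we use an elementary \v{C}ech version of it. Deformations of a manifold obtained by contracting a $(1,1)$-class with a Poisson structure are due to Hitchin \cite{Hitchin}. The role of the map $H^2(X,\CC) \to H^2(X,\cO_X)$ in such arguments appears in \cite{KaledinVerbitsky} and \cite{FiorenzaManetti}. Bakker--Guenancia--Lehn \cite{BGL} deform along symplectic directions to approximate log terminal K\"ahler Calabi--Yau spaces by projective ones.

\subsubsection*{An Example}

Without the Calabi--Yau condition, the answer to our question is negative. Let $S$ be a projective K3 surface, let $C \subset S$ be a smooth ample curve, and let $N = \cO_C(C) \cong \omega_C$. Since $H^1(C,N) \cong \CC$, all non-trivial $N$-torsors $T \to C$ are isomorphic as $C$-schemes. Adding a section at infinity, we obtain a ruled surface $P = T \cup C$. We glue the two copies of $C$ and set
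$$X(S,C) := S \cup_C P.$$

\begin{thm}\label{example}
The simple normal crossing surface $X(S,C)$ is projective. It has an analytic smoothing with smooth total space, and hence a formal smoothing. It has an algebraic smoothing if and only if the Picard number $\rho(S)$ is at least $2$. The same statements hold for $X(S,C) \times \PP^k$ with $k \geq 1$.
\end{thm}

There are quartic surfaces over $\QQ$ with geometric Picard number $1$ by \cite{vanLuijk}, so we obtain counterexamples over $\QQ$ in every dimension $n \geq 2$. For proper varieties, it is remarked in \cite[\S 2]{FFP} that formal smoothability is in general weaker than algebraic smoothability. We are not aware of an earlier projective example. The two theorems have opposite consequences for families.

\begin{cor}\label{families}
In a flat projective family of Calabi--Yau varieties, the algebraically smoothable fibers are parametrized by a Zariski closed set. On the other hand, there is a flat projective family of normal crossing surfaces over an irreducible base in which they are parametrized by a dense countable union of proper closed subsets. This set is neither closed nor constructible.
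\end{cor}

\subsubsection*{Outlook}

The canonical sheaf of $X(S,C)$ is negative on the fibers of $P \to C$. We do not know whether formal smoothability implies algebraic smoothability for all Gorenstein slc varieties with semiample canonical sheaf. The two extreme cases of this question are Theorem~\ref{main} and the case of an ample canonical sheaf.

\section{Hamiltonian Automorphisms}\label{ham-sec}

In this section and the next, $\X \to \Delta$ is a proper flat holomorphic map with central fiber $X$, and $L$ is a line bundle on $X$. We use the Euclidean topology. Let $X_N \subset \X$ be defined by $t^{N+1}$, and let
$$\widehat\cO := \varprojlim \cO_{X_N},$$
a sheaf of $\Ct$-algebras on $X$. By flatness, $t^N\cO_{X_N} \cong \cO_X$. In particular, $\widehat\cO(U) \to \cO_X(U)$ is surjective for every Stein open subset $U \subset X$.

A \emph{bivector} on $\X$ is a homomorphism $\pi: \Omega^2_{\X/\Delta} \to \cO_\X$, where $\Omega^2_{\X/\Delta}$ is the sheaf of relative K\"ahler $2$-forms. It defines a bracket
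$$\{a,b\}_\pi := \pi(da \wedge db),$$
which is $\cO_\Delta$-bilinear and therefore induces brackets on $\cO_{X_N}$ and $\widehat\cO$. We say $\pi$ is \emph{Poisson} if the bracket satisfies the Jacobi identity.

Let $V$ be a finite-dimensional vector space of bivectors, all of which are Poisson. The Jacobi identity is a quadratic condition on $\pi$, so its polarized form holds on $V$ as well. Consequently, every series $s = \sum_{k \geq 1} t^k\pi_k \in tV\llbracket t\rrbracket$ defines a Lie bracket
$$\{a,b\}_s := \sum_{k \geq 1} t^k\{a,b\}_{\pi_k}$$
on $\widehat\cO$. It takes values in $t\widehat\cO$. Hence the Baker--Campbell--Hausdorff series
$$a * b = a + b + \tfrac12\{a,b\}_s + \dots$$
converges and defines a group law on $\widehat\cO$, with $-a$ the inverse of $a$. Likewise, the series
$$\phi_a := \exp\big(\{a,-\}_s\big)$$
converges to an automorphism of the $\Ct$-algebra $\widehat\cO$ which is the identity modulo $t$. We have
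\begin{equation}\label{ham-rules}
\phi_{a*b} = \phi_a \circ \phi_b \qquad \text{and} \qquad \phi_a(\exp b) = \exp(\phi_a(b)).
\end{equation}
Locally constant sections with values in $\Ct$ are central for $*$, and they induce the identity automorphism.

\begin{defn}
Let $c_1(L) \in H^1(X,\Omega^1_X)$ be the image of $L$ under $d\log$. For a bivector $\pi$, we define $P_L(\pi) \in H^2(X,\cO_X)$ as the image of $c_1(L)^2$ under $\pi|_X: \Omega^2_X \to \cO_X$.
\end{defn}

If $L$ has transition functions $\exp(\ell_{ij})$, then $P_L(\pi)$ is represented by the \v{C}ech cocycle
$$p(\pi)_{ijk} := \{\ell_{ij},\ell_{jk}\}_\pi .$$
This formula also fixes our sign convention for the cup product.

\section{Regluing a Deformation}\label{reglue-sec}

\begin{thm}\label{reglue}
Assume that
\begin{itemize}
\item[(a)] the map $H^2(X,\CC) \to H^2(X,\cO_X)$ is surjective;
\item[(b)] there is a finite-dimensional vector space $V$ of Poisson bivectors on $\X$ such that $P_L: V \to H^2(X,\cO_X)$ is surjective.
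\end{itemize}
Then there is a compatible system $(X_N^\sharp,L_N)$ of flat deformations of $(X,L)$ over $A_N$ such that, locally on $X$, the systems $(X_N^\sharp)_N$ and $(X_N)_N$ are isomorphic.
\end{thm}

We fix a finite ordered Stein cover $\U = \{U_i\}$ of $X$. It computes the cohomology of $\cO_X$. After refining it, we can assume that $L$ has transition functions $\exp(\ell_{ij})$ and, by (a), that every class in $H^2(X,\cO_X)$ is represented by a cocycle in $Z^2(\U,\CC)$. Then
$$c := \delta\ell \in Z^2(\U,2\pi i\ZZ),$$
where $\delta$ is the \v{C}ech differential. Our unknowns are
$$s \in tV\llbracket t\rrbracket, \qquad \theta,\lambda \in C^1(\U,\widehat\cO), \qquad \kappa \in Z^2(\U,\CC)\llbracket t\rrbracket,$$
subject to $\theta \equiv \lambda \equiv \ell$ and $\kappa \equiv c$ modulo $t$. We form $*$ and $\phi_{ij} := \phi_{\theta_{ij}}$ with the bracket $\{-,-\}_s$. For $i < j < k$, we want to solve
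\begin{align}
\theta_{ij} * \theta_{jk} * (-\theta_{ik}) &= \kappa_{ijk}, \label{eq-glue}\\
\lambda_{ij} + \phi_{ij}(\lambda_{jk}) - \lambda_{ik} &= c_{ijk}. \label{eq-bundle}
\end{align}
The first equation makes the $\phi_{ij}$ a gluing datum, and the second one gives a line bundle on the glued space. Both hold modulo $t$.

Suppose they hold modulo $t^N$ for some $N \geq 1$. Modulo $t^{N+1}$, the left hand sides are then of the form $\kappa + t^Ne$ and $c + t^Nf$ with unique $e,f \in C^2(\U,\cO_X)$. We call $e$ and $f$ the \emph{defects}.

\begin{lemma}\label{cocycles}
The defects are cocycles.
\end{lemma}
\begin{proof}
We compute modulo $t^{N+1}$. Let $\gamma_{ijk}$ be the left hand side of \eqref{eq-glue}. Since $\gamma = \kappa + t^Ne$ and $s$ is divisible by $t$, every $\gamma_{ijk}$ is central. By associativity,
$$\gamma_{ijk} * \gamma_{ikl} = \big(\theta_{ij} * \gamma_{jkl} * (-\theta_{ij})\big) * \gamma_{ijl},$$
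and for central elements, this identity reads $\delta\gamma = 0$. Because $\delta\kappa = 0$, we find $\delta e = 0$.

Let $\mu_{ijk}$ be the left hand side of \eqref{eq-bundle}. Expanding, we get
$$\phi_{ij}(\mu_{jkl}) - \mu_{ikl} + \mu_{ijl} - \mu_{ijk} = (\phi_{ij}\phi_{jk} - \phi_{ik})(\lambda_{kl}).$$
The right hand side vanishes by \eqref{ham-rules} since $\gamma_{ijk}$ is central. The left hand side is $\delta c + t^N\delta f$ since $\phi_{ij}$ fixes both $c$ and $t^Nf$. Thus $\delta f = 0$.
\end{proof}

\begin{lemma}\label{variation}
Let $\pi \in V$, let $\theta',\lambda' \in C^1(\U,\cO_X)$, and let $\kappa' \in Z^2(\U,\CC)$. Lift $\theta'$ and $\lambda'$ to $\widehat\cO$, and add $t^N(\pi,\theta',\lambda',\kappa')$ to $(s,\theta,\lambda,\kappa)$. Then the equations still hold modulo $t^N$, and the new defects are
$$e + \delta\theta' - \kappa' + \tfrac12\, p(\pi) \qquad \text{and} \qquad f + \delta\lambda' + p(\pi).$$
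\end{lemma}
\begin{proof}
The left hand sides of the two equations are
\begin{gather*}
(\delta\theta)_{ijk} + \tfrac12\{\theta_{ij},\theta_{jk}\}_s - \tfrac12\{\theta_{ij} + \theta_{jk},\theta_{ik}\}_s + \dots, \\
(\delta\lambda)_{ijk} + \{\theta_{ij},\lambda_{jk}\}_s + \dots,
\end{gather*}
where the omitted terms contain at least two brackets. Every bracket is divisible by $t$. Modulo $t^{N+1}$, the omitted terms are therefore unchanged, and a term $\{a,b\}_s$ changes by $t^N\{a|_X,b|_X\}_\pi$. Finally, $\{\ell_{ij} + \ell_{jk},\ell_{ik}\}_\pi = 0$ because $\ell_{ij} + \ell_{jk} - \ell_{ik}$ is locally constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reglue}]
We start with $s = 0$, with $\kappa = c$, and with arbitrary lifts $\theta,\lambda$ of $\ell$. Assume the equations hold modulo $t^N$. By Lemma~\ref{cocycles} and (b), there are $\pi$ and $\lambda'$ with $f + \delta\lambda' + p(\pi) = 0$. Once $\pi$ is chosen, our choice of $\U$ gives $\kappa'$ and $\theta'$ with $e + \frac12 p(\pi) = \kappa' - \delta\theta'$. By Lemma~\ref{variation}, the corrected data solve the equations modulo $t^{N+1}$. The corrections converge $t$-adically to a solution.

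By \eqref{eq-glue} and \eqref{ham-rules}, we have $\phi_{ij}\phi_{jk} = \phi_{ik}$. Thus we can glue the spaces $X_N|_{U_i}$ by identifying a function $a$ in the $j$-th chart with $\phi_{ij}(a)$ in the $i$-th chart. We obtain a compatible system of flat deformations $X_N^\sharp$ of $X$, which is locally isomorphic to the original one. Consider $g_{ij} := \exp(\lambda_{ij})$ as a function in the $i$-th chart. Then \eqref{eq-bundle} gives $g_{ij}\cdot\phi_{ij}(g_{jk}) = g_{ik}$, so the $g_{ij}$ define compatible line bundles $L_N$ on $X_N^\sharp$. They restrict to $L$ since $\lambda \equiv \ell$ modulo $t$.
\end{proof}

\section{Bivectors on Calabi--Yau Smoothings}\label{bivector-sec}

We verify assumption (b) of Theorem~\ref{reglue}. For $n \leq 1$, we have $H^2(X,\cO_X) = 0$ and can take $V = 0$, so we assume $n \geq 2$ until the end of Proposition~\ref{enough}.

\subsubsection*{Hodge Theory of Semistable Degenerations}

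Let $\Y \to \Delta$ be a \emph{semistable degeneration} of relative dimension $n$. This means that $\Y$ is a complex manifold, that the map is proper and smooth away from $0$, and that the central fiber $Y$ is a reduced simple normal crossing divisor. We assume that $Y$ is projective; $\Y$ need not be. We write
$$\W^p_\Y := \Omega^p_{\Y/\Delta}(\log Y), \qquad \W^p_Y := \W^p_\Y|_Y,$$
so that $\W^n_\Y \cong \omega_\Y$ and $\W^n_Y \cong \omega_Y$. We use two known results.
\begin{itemize}
\item[(S)] The spectral sequence $H^q(Y,\W_Y^p) \Rightarrow \HH^{p+q}(Y,\W_Y^\bullet)$ degenerates at $E_1$, and $\HH^k(Y,\W_Y^\bullet) \cong H^k(\Y_t,\CC)$ for $t \neq 0$. This is due to Steenbrink; see \cite[\S 11.2]{PetersSteenbrink}.
\item[(N)] For an ample line bundle $A$ on $Y$, the cup product with $c_1(A)^r$ is an isomorphism $\HH^{n-r}(Y,\W_Y^\bullet) \to \HH^{n+r}(Y,\W_Y^\bullet)$. Moreover, $h^q(Y,\W^p_Y) = h^p(Y,\W^q_Y)$. This is \cite[Thm.~9.14, Cor.~9.15]{Nakkajima}, based on work of M.~Saito; see also \cite{Achinger}.
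\end{itemize}

\begin{lemma}\label{hodge}
After shrinking $\Delta$, the following holds.
\begin{itemize}
\item[(1)] The restriction $H^0(\Y,\W^p_\Y) \to H^0(Y,\W^p_Y)$ is surjective for every $p$.
\item[(2)] For $t \neq 0$, every holomorphic form on $\Y_t$ is closed.
\item[(3)] For an ample line bundle $A$ on $Y$ with class $c_1(A) \in H^1(Y,\W^1_Y)$, the map
$$c_1(A)^2: H^0(Y,\W_Y^{n-2}) \to H^2(Y,\W^n_Y)$$
is bijective.
\end{itemize}
\end{lemma}
\begin{proof}
By semicontinuity and (S), we have
$$b_k(\Y_t) \leq \sum_{p+q=k} h^q(\Y_t,\Omega^p_{\Y_t}) \leq \sum_{p+q=k} h^q(Y,\W^p_Y) = b_k(\Y_t)$$
for small $t \neq 0$. Equality on the left means that the Hodge--de Rham spectral sequence of $\Y_t$ degenerates at $E_1$, which gives (2). Equality in the middle gives (1) by Grauert's base change theorem.

Let $F$ be the Hodge filtration. By (S), the source in (3) is $F^{n-2}\HH^{n-2}$, and the target is $F^n\HH^{n+2}$. The de Rham class of $A$ lies in $F^1\HH^2$, so the map in (3) is the restriction of the isomorphism in (N). Hence it is injective. By Serre duality and the symmetry in (N),
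$$h^2(Y,\W^n_Y) = h^{n-2}(Y,\cO_Y) = h^0(Y,\W^{n-2}_Y),$$
so it is bijective.
\end{proof}

\begin{lemma}\label{poisson}
Let $M$ be a compact complex manifold with a holomorphic volume form $\varpi$. If all holomorphic forms on $M$ are closed, then every holomorphic bivector field $\pi$ on $M$ is Poisson.
\end{lemma}
\begin{proof}
Since $d\varpi = 0$, the Cartan formula for the Schouten--Nijenhuis bracket gives
$$\iota_{[\pi,\pi]}\varpi = \pm\big(2\,\iota_\pi d(\iota_\pi\varpi) - d(\iota_\pi\iota_\pi\varpi)\big) = 0.$$
As $\varpi$ vanishes nowhere, $[\pi,\pi] = 0$.
\end{proof}

\subsubsection*{From Logarithmic Forms to Bivectors}

If $\X \to \Delta$ is an analytic smoothing of an slc variety, then $\X$ satisfies Serre's condition $S_2$ and is smooth in codimension one. Thus $\X$ is normal.

\begin{prop}\label{enough}
Let $X$ be a projective slc variety with an ample line bundle $L$, and let $\X \to \Delta$ be an analytic smoothing. Assume that $X$ is Calabi--Yau, or that $rK_\X \sim 0$ for some $r \geq 1$. Then, after shrinking $\Delta$, every bivector on $\X$ is Poisson, and every class in $H^2(X,\cO_X)$ is of the form $P_L(\pi)$.
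\end{prop}
\begin{proof}
\emph{Step 1: a semistable model.} In both cases, $K_\X$ is $\QQ$-Cartier. Since $X$ is slc, the pair $(\X,X)$ is log canonical by inversion of adjunction; see \cite{Kawakita}, and \cite[Thm.~1.1]{Fujino} for analytic spaces.

If $X$ is Calabi--Yau, we set $\X_1 := \X$. Otherwise, let $\X_1 \to \X$ be the cyclic cover defined by $rK_\X \sim 0$. It is \'etale wherever $\X \to \Delta$ is smooth, and $\X_1$ is normal with trivial canonical sheaf. Its central fiber is a generically reduced Cartier divisor on a normal space, hence reduced. (If $\X_1$ is disconnected, we apply the results below to each component.)

By semistable reduction \cite{KKMS}, there is a base change $\Delta' \to \Delta$, $t = \tau^d$, and a semistable degeneration $\Y \to \Delta'$ with a map
$$g: \Y \to \X' := \X_1 \times_\Delta \Delta'$$
which is the blow-up of an ideal cosupported in the central fiber $X'$ of $\X'$. In particular, there is a divisor $E$ supported in $Y$ such that $\cO_\Y(-E)$ is $g$-ample.

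The space $\X'$ is normal, and $\omega_{\X'}$ is a line bundle with trivial restriction to $X'$. The map $h: \X' \to \X$ is the quotient by a finite group $G$, and it is \'etale outside $X'$. Since $K_{\X'} + X' = h^*(K_\X + X)$, the pair $(\X',X')$ is log canonical; cf.~\cite[Prop.~5.20]{KM98}. The line bundle $L' := h^*L$ on $X'$ is ample. Therefore,
$$A := g^*L'^{\otimes k} \otimes \cO_\Y(-E)|_Y$$
is ample for $k \gg 0$, and Lemma~\ref{hodge} applies to $\Y$.

\emph{Step 2: canonical sheaves.} Every $g$-exceptional divisor is a component of $Y = g^*X'$. Its discrepancy with respect to $(\X',X')$ is at least $-1$, so its discrepancy with respect to $\X'$ is at least $0$. Thus $g_*\omega_\Y = \omega_{\X'}$. We have $R^ig_*\omega_\Y = 0$ for $i > 0$ by Grauert--Riemenschneider vanishing \cite{Takegoshi}. Pushing forward the sequence
$$0 \to \omega_\Y \xrightarrow{\ \tau\ } \omega_\Y \to \omega_Y \to 0,$$
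we find $g_*\omega_Y = \omega_{\X'}|_{X'}$ and $R^ig_*\omega_Y = 0$ for $i > 0$.

By Lemma~\ref{hodge}(1), a generator of $\omega_{\X'}|_{X'}$ lifts to a section $\varpi$ of $g_*\W^n_\Y = \omega_{\X'}$. After shrinking the disk, it generates $\omega_{\X'}$. Multiplication with $\varpi$ then gives an isomorphism
\begin{equation}\label{H2-iso}
H^2(X',\cO_{X'}) \cong H^2(Y,\W^n_Y).
\end{equation}

\emph{Step 3: bivectors on $\X'$.} A form $\alpha \in H^0(\Y,\W_\Y^{n-2})$ defines a bivector $\pi_\alpha$ on $\X'$ by
$$\pi_\alpha(\beta)\cdot\varpi = g^*\beta \wedge \alpha \ \in\ g_*\W^n_\Y = \cO_{\X'}\cdot\varpi, \qquad \beta \in \Omega^2_{\X'/\Delta'}.$$
By construction, \eqref{H2-iso} maps $P_{L'}(\pi_\alpha)$ to $c_1(g^*L')^2 \cdot \alpha|_Y$.

If $e_i$ are local equations of $E$, then the $d\log e_i$ are sections of $\W^1_\Y$. Hence the class of $\cO_\Y(-E)|_Y$ in $H^1(Y,\W^1_Y)$ is zero, and $c_1(A) = k\,c_1(g^*L')$ in this group. Now Lemma~\ref{hodge}(1) and (3) show that $\alpha \mapsto P_{L'}(\pi_\alpha)$ is surjective onto $H^2(X',\cO_{X'})$.

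\emph{Step 4: descent to $\X$.} Let $R: h_*\cO_{\X'} \to \cO_\X$ be the average over $G$. It maps functions vanishing on $X'$ to functions vanishing on $X$. As $X$ is reduced, it induces a retraction $R_0: h_*\cO_{X'} \to \cO_X$, so $R_0: H^2(X',\cO_{X'}) \to H^2(X,\cO_X)$ is surjective. For a bivector $\pi'$ on $\X'$, the formula
$$\pi(\beta) := R\big(\pi'(h^*\beta)\big)$$
defines a bivector on $\X$, and $P_L(\pi) = R_0(P_{L'}(\pi'))$. Thus $P_L$ is surjective.

\emph{Step 5: the Jacobi identity.} Let $\pi$ be any bivector on $\X$. For $t = \tau^d \neq 0$, its restriction to $\X_t$ lifts to the \'etale cover $\X'_\tau = \Y_\tau$. There it is Poisson by Lemma~\ref{hodge}(2) and Lemma~\ref{poisson}. Hence the Jacobi identity holds on $\X \setminus X$. Since $\X$ is reduced, it holds everywhere.
\end{proof}

\begin{thm}\label{main-precise}
Let $X$, $L$, and $\X$ be as in Proposition~\ref{enough}, with $X$ of any dimension. Then there is a flat projective family $\X^\sharp \to \Spec \Ct$ with central fiber $X$ and smooth generic fiber such that $L$ extends to $\X^\sharp$, and such that
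$$\widehat\cO_{\X^\sharp,x} \cong \widehat\cO_{\X,x}$$
as $\Ct$-algebras for every closed point $x \in X$. Moreover, $(X,L)$ has a projective smoothing.
\end{thm}
\begin{proof}
An slc variety has Du Bois singularities by \cite[Cor.~6.32]{Kollar}. On a proper variety with Du Bois singularities, $H^2(X,\CC) \to H^2(X,\cO_X)$ is surjective; see \cite[Ch.~6]{Kollar}. This is assumption (a) of Theorem~\ref{reglue}, and (b) follows from Proposition~\ref{enough}. We obtain a system $(X_N^\sharp,L_N)$ with $(X_N^\sharp)_N$ locally isomorphic to $(X_N)_N$. The condition on Fitting ideals is local, so $(X_N^\sharp)_N$ is a formal smoothing. Now we apply Lemma~\ref{algebraize}. The completed local rings depend only on the infinitesimal neighborhoods, so they are those of $\X$.
\end{proof}

Theorem~\ref{main} follows from Theorem~\ref{main-precise} and Lemma~\ref{formal-analytic}.

\section{Example: A Surface Without Algebraic Smoothings}\label{ex-sec}

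Let $X = X(S,C) = S \cup_C P$ be as in the Introduction, and let $\nu: P \to C$ be the ruling. Since $P \setminus C = T$ is an $N$-torsor, the normal bundle of $C$ in $P$ is $N^{-1}$. We use the vanishings
$$H^1(S,\cO_S) = 0 \qquad \text{and} \qquad H^1(S,\cO_S(C)) = 0,$$
as well as the fact that the pairing $H^1(S,\Theta_S) \times H^1(S,\Omega^1_S) \to H^2(S,\cO_S) \cong \CC$ is perfect. For the deformation theory of K3 surfaces, see \cite{Huybrechts}.

\subsubsection*{Construction of Smoothings}

\begin{lemma}\label{blow-up}
Let $\cS$ be a deformation of $S$ over a disk or a smooth pointed curve, with Kodaira--Spencer class $\xi \in H^1(S,\Theta_S)$. If $\xi \cdot c_1(C) \neq 0$, then the blow-up of $\cS$ in $C$ is a semistable degeneration with central fiber $X$.
\end{lemma}
\begin{proof}
The central fiber is the union of $S$ and the bundle of lines in $N_{C/\cS}$. They meet in the section given by the subbundle $N$ in
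$$0 \to N \to N_{C/\cS} \to \cO_C \to 0.$$
The complement of this section is the $N$-torsor of splittings of the sequence. Splittings correspond to first order liftings of $C$ in $\cS$. If $C$ lifts to first order, then so does $\cO_S(C)$, and hence $\xi\cdot c_1(C) = 0$. Thus the torsor is non-trivial.
\end{proof}

Deformations of $S$ are unobstructed, so an analytic family as in the lemma exists. This gives an analytic smoothing $\X$ of $X$ with smooth total space. Let $q: X \to S$ be the map which is the identity on $S$ and $\nu$ on $P$. The line bundle $\cO_\X(-P)|_X$ is $q$-ample, so $X$ is projective.

If $\rho(S) \geq 2$, then there is an ample line bundle $H$ whose class is not proportional to that of $C$. We choose $\xi$ with $\xi\cdot c_1(H) = 0$ and $\xi\cdot c_1(C) \neq 0$. The moduli stack of polarized K3 surfaces is smooth, so $\xi$ is the Kodaira--Spencer class of a projective family over a smooth curve. Lemma~\ref{blow-up} then gives an algebraic smoothing of $X$.

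\subsubsection*{The Obstruction}

We need to control all smoothings of $X$, including those with singular total space. We use the following result \cite[Prop.~11.4]{KM92}. Let $q: Z \to Z'$ be a morphism of compact complex spaces with $q_*\cO_Z = \cO_{Z'}$ and $R^1q_*\cO_Z = 0$. Then every deformation $\Z$ of $Z$ over a germ induces a deformation $\Z'$ of $Z'$ and a morphism $\Z \to \Z'$ extending $q$.

Our map $q: X \to S$ satisfies the assumptions. Indeed, the kernel of $\cO_X \to \cO_S$ is $\cO_P(-C)$, and $R\nu_*\cO_P(-C) = 0$. Thus every analytic smoothing $\X \to \Delta$ of $X$ comes with a morphism $q: \X \to \cS$ to a smooth family of K3 surfaces.

\begin{prop}\label{no-extension}
The line bundle $\cO_S(C)$ does not extend to $\cS$.
\end{prop}
\begin{proof}
Assume that $\cL$ is an extension. Since $H^1(S,\cO_S(C)) = 0$, all sections of $\cO_S(C)$ extend to sections of $\cL$. Let $\sigma$ be an extension of the equation of $C$.

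Around a point of $C$, the Morse lemma with parameters gives an equation $xy = \psi(z,t)$ for $\X$, where $S = \{y = t = 0\}$ and $P = \{x = t = 0\}$. The function $\psi$ is divisible by $t$, and it is not zero because $\X_t$ is smooth. After moving to a general nearby point of $C$ and multiplying $y$ with a unit, the equation becomes
$$xy = t^m, \qquad m \geq 1.$$
We trivialize $\cL$ near this point and expand
$$q^*\sigma = \sum_{i \geq 0} a_i(z,t)\,x^i + \sum_{j \geq 1} b_j(z,t)\,y^j.$$
Here $a_1(z,0) \neq 0$ since $\sigma|_S$ has a simple zero along $C$. On the locus $y \neq 0$, the functions $y,z,t$ are coordinates, and
\begin{equation}\label{expansion}
q^*\sigma = \sum_{i \geq 0} a_i(z,t)\,t^{mi}y^{-i} + \sum_{j \geq 1} b_j(z,t)\,y^j.
\end{equation}

Let $k \geq 1$ be the vanishing order of $q^*\sigma$ along $P$. Then
$$u := (t^{-k}q^*\sigma)|_P$$
is a non-zero meromorphic section of $\nu^*N$, and it is holomorphic on $T$. The coefficient of $y^{-1}$ in \eqref{expansion} shows $k \leq m$. Moreover, \eqref{expansion} shows that $u$ has no pole along $C$ if $k < m$, and a pole of order exactly one if $k = m$.

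If $k < m$, then $u = \nu^*w$ for some $w \in H^0(C,N)$. Since $H^1(S,\cO_S) = 0$, the section $w$ lifts to a section of $\cO_S(C)$, and hence to a section $\tilde w$ of $\cL$. Replacing $\sigma$ with $\sigma - t^k\tilde w$ preserves $\sigma|_S$ and increases $k$. After finitely many steps, we have $k = m$.

Now $u$ is a section of $\nu^*N \otimes \cO_P(C)$ whose restriction to $C$ is not zero. This line bundle is trivial on $C$, so the divisor of $u$ is disjoint from $C$. In particular, it contains no fiber of $\nu$. It has degree one on the fibers, so it is a section of $T \to C$. This is impossible because $T$ is a non-trivial torsor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{example}]
For $X$, it remains to exclude algebraic smoothings when $\rho(S) = 1$. Such a smoothing restricts to an analytic smoothing $\X \to \Delta$ all of whose fibers are Moishezon. The map $q: \X \to \cS$ is an isomorphism over a neighborhood of $S \setminus C$. Hence $\X_t \to \cS_t$ is bimeromorphic for small $t \neq 0$, and all these K3 surfaces $\cS_t$ are projective.

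The lattice $H^2(\cS,\ZZ) = H^2(S,\ZZ)$ is countable. Thus some non-zero class $v$ is of type $(1,1)$ on uncountably many fibers, and then on all fibers. Because $\rho(S) = 1$, the class $v$ is proportional to $c_1(C)$. Therefore, $c_1(C)$ has image zero in $H^2(\cS_t,\cO_{\cS_t})$ for all $t$. These spaces form a line bundle on $\Delta$ whose space of sections is $H^2(\cS,\cO_\cS)$. By the exponential sequence, $\cO_S(C)$ extends to $\cS$, contradicting Proposition~\ref{no-extension}.

For $X \times \PP^k$, the existence statements follow by taking products. Conversely, an analytic smoothing $\Z$ of $X \times \PP^k$ maps to a deformation $\X$ of $X$ by \cite[Prop.~11.4]{KM92}. The map is smooth and surjective on central fibers, so it is smooth and surjective after shrinking $\Delta$. Thus $\X$ is a smoothing of $X$. If the fibers $\Z_t$ are Moishezon, then so are their images $\X_t$, and we have just excluded this for $\rho(S) = 1$.
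\end{proof}

\begin{rem}
The smooth fibers in Lemma~\ref{blow-up} are K3 surfaces. Hence it does not suffice to impose the Calabi--Yau condition in Theorem~\ref{main} on the general fiber.
\end{rem}

\subsubsection*{Smoothability in Families}

\begin{proof}[Proof of Corollary~\ref{families}]
The first statement is local on the base. We can thus embed the family in a projective space by the complete linear system of a relatively very ample line bundle without higher cohomology on the fibers. Let $(X,L)$ be a fiber. If its Hilbert point lies in the closure of the locus of smooth subschemes, then $X$ has an algebraic smoothing. Conversely, if $X$ has an algebraic smoothing, then $(X,L)$ has a projective smoothing by Theorem~\ref{main}. The sections of $L$ extend to it, so the Hilbert point lies in that closure. This is a closed condition on the base.

For the second statement, let $B$ be the irreducible variety of pairs $(S,C)$ consisting of a smooth quartic surface and a smooth plane section. The spaces $H^1(C,N)$ form a line bundle on $B$. We replace $B$ with an affine open subset on which it is trivial. A generator defines a family of non-trivial torsors, and gluing yields a flat family with fibers $X(S,C)$. The line bundles $\cO_S(kC)$ on $S$ and $\nu^*N^{\otimes(k+1)} \otimes \cO_P(C)$ on $P$ agree on $C$, and they are ample for $k \gg 0$, so the family is projective. By Theorem~\ref{example}, the algebraically smoothable fibers lie exactly over the Noether--Lefschetz locus $\{\rho(S) \geq 2\}$. This locus is a countable union of proper closed subsets, and it is dense; see \cite[\S 3.3, \S 5.3]{Voisin}. It contains no non-empty open subset, so it is not constructible.
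\end{proof}

\section{Appendix}

\subsection{Comparing Smoothings}

We include two standard arguments for convenience. Throughout, $X$ is a projective variety of dimension $n$. By GAGA, it makes no difference whether we consider its infinitesimal deformations as schemes or as complex spaces.

Fitting ideals commute with base change. For a flat deformation of $X$, the ideal $\Fitt_n$ of the relative differentials defines the locus where the family is not smooth. If $t^a \in \Fitt_n + (t^{a+1})$ in the local ring at a point of $X$, then $t^a \in \Fitt_n$ there, because $1 + tb$ is a unit for every $b$. By properness, a deformation over $\Delta$ or $\Ct$ whose $a$-th truncation satisfies $t^a \in \Fitt_n$ is therefore smooth away from the central fiber, after shrinking $\Delta$ in the first case.

\begin{lemma}\label{formal-analytic}
The variety $X$ has a formal smoothing if and only if it has an analytic smoothing.
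\end{lemma}
\begin{proof}
For an analytic smoothing, $\Fitt_n$ is cosupported in $X$. It contains a power of $t$ by the Nullstellensatz and the compactness of $X$, so the truncations form a formal smoothing.

Conversely, $X$ has a versal deformation over an analytic germ by \cite{Grauert}. A formal smoothing is induced by a formal arc in this germ. By \cite{Artin}, there is a convergent arc which agrees with it modulo $t^{a+1}$. By the above discussion, the induced family is an analytic smoothing.
\end{proof}

\begin{lemma}\label{algebraize}
Let $(X_N)_N$ be a formal smoothing of $X$, and let $L_N$ be compatible extensions of an ample line bundle $L$. Then $(X_N,L_N)_N$ is the system of truncations of a flat polarized projective family over $\Ct$ with smooth generic fiber. Moreover, $(X,L)$ has a projective smoothing.
\end{lemma}
\begin{proof}
By Serre vanishing, the sections of a fixed high power of $L$ lift to all orders. They embed the $X_N$ compatibly in a projective space over $A_N$. Grothendieck's existence theorem gives the family over $\Ct$ together with its line bundle, and the generic fiber is smooth by the above discussion.

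The polarized family descends to a flat one over a finitely generated $\CC$-subalgebra $\Lambda \subset \Ct$. The integral scheme $\Spec \Lambda$ has a closed point with fiber $(X,L)$, and the family is smooth over a dense open subset. We choose an irreducible curve through the point which meets this open subset, normalize it, and remove finitely many points. The pullback of the family is a projective smoothing of $(X,L)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Achinger} P.~Achinger. Hodge symmetry for rigid varieties via log hard Lefschetz. arXiv:2005.02246.

\bibitem{Artin} M.~Artin. On the solutions of analytic equations. \emph{Invent. Math.} 5 (1968).

\bibitem{BGL} B.~Bakker, H.~Guenancia, and C.~Lehn. Algebraic approximation and the decomposition theorem for K\"ahler Calabi--Yau varieties. \emph{Invent. Math.} 228 (2022).

\bibitem{CLM} K.~Chan, N.~C.~Leung, and Z.~N.~Ma. Geometry of the Maurer--Cartan equation near degenerate Calabi--Yau varieties. \emph{J. Differential Geom.} 125 (2023).

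\bibitem{FFP} B.~Fantechi, M.~Franciosi, and R.~Pardini. Smoothing semi-smooth stable Godeaux surfaces. arXiv:2105.00786.

\bibitem{FMR} B.~Fantechi and R.~M.~Mir\'o-Roig. Smoothings of lci proper schemes. arXiv:2508.04343.

\bibitem{FeltenGerstenhaber} S.~Felten. Log smooth deformation theory via Gerstenhaber algebras. \emph{Manuscripta Math.} 167 (2022).

\bibitem{FeltenBook} S.~Felten. \emph{Global Logarithmic Deformation Theory}. Lecture Notes in Math. 2373, Springer, 2025. See Theorem~1.8.1 of arXiv:2310.07949.

\bibitem{FFR} S.~Felten, M.~Filip, and H.~Ruddat. Smoothing toroidal crossing spaces. \emph{Forum Math. Pi} 9 (2021).

\bibitem{FiorenzaManetti} D.~Fiorenza and M.~Manetti. Formality of Koszul brackets and deformations of holomorphic Poisson manifolds. \emph{Homology Homotopy Appl.} 14 (2012).

\bibitem{Friedman} R.~Friedman. Global smoothings of varieties with normal crossings. \emph{Ann. of Math.} 118 (1983).

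\bibitem{Fujino} O.~Fujino. Log canonical inversion of adjunction. arXiv:2308.03498.

\bibitem{Grauert} H.~Grauert. Der Satz von Kuranishi f\"ur kompakte komplexe R\"aume. \emph{Invent. Math.} 25 (1974).

\bibitem{Hitchin} N.~Hitchin. Deformations of holomorphic Poisson manifolds. \emph{Mosc. Math. J.} 12 (2012).

\bibitem{Huybrechts} D.~Huybrechts. \emph{Lectures on K3 Surfaces}. Cambridge University Press, 2016.

\bibitem{KaledinVerbitsky} D.~Kaledin and M.~Verbitsky. Period map for non-compact holomorphically symplectic manifolds. \emph{Geom. Funct. Anal.} 12 (2002).

\bibitem{Kawakita} M.~Kawakita. Inversion of adjunction on log canonicity. \emph{Invent. Math.} 167 (2007).

\bibitem{KN} Y.~Kawamata and Y.~Namikawa. Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi--Yau varieties. \emph{Invent. Math.} 118 (1994).

\bibitem{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford, and B.~Saint-Donat. \emph{Toroidal Embeddings I}. Lecture Notes in Math. 339, Springer, 1973.

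\bibitem{Kollar} J.~Koll\'ar. \emph{Singularities of the Minimal Model Program}. With the collaboration of S.~Kov\'acs. Cambridge University Press, 2013.

\bibitem{KM92} J.~Koll\'ar and S.~Mori. Classification of three-dimensional flips. \emph{J. Amer. Math. Soc.} 5 (1992).

\bibitem{KM98} J.~Koll\'ar and S.~Mori. \emph{Birational Geometry of Algebraic Varieties}. Cambridge University Press, 1998.

\bibitem{vanLuijk} R.~van Luijk. K3 surfaces with Picard number one and infinitely many rational points. \emph{Algebra Number Theory} 1 (2007).

\bibitem{Nakkajima} Y.~Nakkajima. Signs in weight spectral sequences, monodromy-weight conjectures, log Hodge symmetry and degenerations of surfaces. \emph{Rend. Sem. Mat. Univ. Padova} 116 (2006).

\bibitem{Nobile} A.~Nobile. From formal smoothings to geometric smoothings. arXiv:2211.14089.

\bibitem{PetersSteenbrink} C.~Peters and J.~Steenbrink. \emph{Mixed Hodge Structures}. Springer, 2008.

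\bibitem{Takegoshi} K.~Takegoshi. Relative vanishing theorems in analytic spaces. \emph{Duke Math. J.} 52 (1985).

\bibitem{Tenie} A.~Tenie. Global smoothing of singular Fano and Calabi--Yau varieties. arXiv:2602.07615.

\bibitem{Tziolas} N.~Tziolas. Smoothings of schemes with nonisolated singularities. \emph{Michigan Math. J.} 59 (2010).

\bibitem{Voisin} C.~Voisin. \emph{Hodge Theory and Complex Algebraic Geometry II}. Cambridge University Press, 2003.

\end{thebibliography}

\end{document}
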